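# A priori estimates for the L_p and Orlicz–Minkowski problems at all non-critical exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a priori estimates for all positive solutions of the $L_p$ Minkowski problem in $\mathbb R^n$, for every $p<1$ other than $p=-n$, with no symmetry assumption. This answers a problem of Chen, Feng and Liu in all dimensions. We deduce uniqueness for nearly constant data in the whole range $-n<p<1$, answering a problem of Böröczky, Chen, Liu and Saroglou, and convergence of the corresponding Gauss curvature flows from arbitrary convex initial data. We also show that, in a natural monotone class of Orlicz functions, the centro-affine problem is the only Orlicz–Minkowski problem that is not solvable for every positive continuous density.

## 1. Introduction

Let $n\ge2$ and let $\mathbb S$ be the unit sphere of $\mathbb R^n$, with area measure $dx$. For a convex body $K$, let $h=h_K$ be its support function, $S_K$ its surface area measure and $V(K)$ its volume. The Orlicz–Minkowski problem asks for a convex body $K$ containing the origin $o$, and a constant $\kappa>0$, such that
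$$\varphi(h)\,dS_K=\kappa f\,dx. \tag{1}$$
For smooth bodies this reads $\varphi(h)\det(\nabla^2h+hI)=\kappa f$. The model case is the $L_p$ Minkowski problem
$$h^{1-p}\,dS_K=f\,dx. \tag{2}$$
We call a solution *positive* if $h>0$, that is, if $o\in\operatorname{int}K$.

Liu and Lu [LL1] solved (1) for smooth even $f$ by a Gauss curvature flow, under growth conditions on $\varphi$ modelled on $p>-n$. Variational results under such conditions are in [CW, BBCY, HLYZ, JL, BBC]. Guang, Li and Wang [GLW] solved (2) for $p<-n$ by a topological argument. These methods control only the solution they construct. Degree theory and uniqueness arguments need an estimate for *all* solutions. To my knowledge, the best previous results for $p<1$ are the following.

* **Estimates.** Chen, Feng and Liu [CFL] asked whether $\lambda^{-1}\le f\le\lambda$ bounds the diameter of positive solutions when $p=0$. The question is stated for $0\le p<1$ in [BS, Problem 1.3]. The estimate was known for $n\le4$ [CFL, BS, BCLS], for symmetric bodies [CHLL], and for $\lambda$ close to $1$ [BS, BCLS]. The results of [BCLS] reach $p>-1$. For $-n<p<-1$ the estimate is false [JLW]. Further estimates are known in the plane [D1] and for constant $f$ [D2, LL2].
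* **Uniqueness.** For $f\equiv1$ and $-n<p<1$, the unit ball is the only positive solution [BCD]. For $f$ close to $1$ in a Hölder norm, uniqueness was known for $-1<p<1$ [CFL, BS, BCLS]. The range $-n<p\le-1$ is [BCLS, Problem 1.4].

**Theorem 1.** *Let $p<1$, let $f$ be measurable with $\lambda^{-1}\le f\le\lambda$, and let $K$ be a positive solution of (2).*

*(a) If $-1\le p<1$, then $\max h\le C$ and $V(K)\ge1/C$, where $C=C(n,p,\lambda)$.*

*(b) If $p<-1$ and $p\ne-n$, there is $\varepsilon_0(n,p)>0$ with the following property. If a positive $\tilde f\in C^1(\mathbb S)$ satisfies $|\tilde f/f-1|\le\varepsilon_0$ and $|\nabla\log\tilde f|\le\Lambda$, then the same bounds hold with $C=C(n,p,\lambda,\Lambda)$. In particular they hold for continuous $f$, with $C$ depending only on $n,p,\lambda$ and the modulus of continuity of $f$.*

*(c) In either case, if $p\le2-n$ then also $\min h\ge1/C$.*

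Both ranges are sharp. At $p=-n$ and $f\equiv1$, all centred ellipsoids of a fixed volume are solutions. For every $p<-1$, the constant cannot depend on $n,p,\lambda$ alone (Remark 7).

**Theorem 2.** *For $-n<p<1$ there is $\varepsilon(n,p)>0$ such that, for every measurable $f$ with $|f-1|\le\varepsilon$, equation (2) has exactly one solution. This solution is positive.*

Only closeness in $L^\infty$ is required, so this improves the known results for $p>-1$ as well.

**Theorem 3.** *Let $\varphi$ be continuous and nondecreasing on $[0,\infty)$, with $\varphi(0)=0$ and $\varphi>0$ on $(0,\infty)$. Suppose that $\varphi(s)/s^{n+1}$ is monotone. Then (1) is solvable for every positive continuous $f$ if and only if $\varphi(s)/s^{n+1}$ is not constant.*

This covers arbitrarily fast growth, such as $s^{n+1}e^s$. It also covers arbitrarily small monotone perturbations of the critical function, in either direction.

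**Corollary 4.** *Let $\alpha>1/(n+1)$ and $p=1-1/\alpha$, and let $f$ be smooth with $|f-1|\le\varepsilon(n,p)$. Evolve any smooth closed hypersurface with positive principal curvatures by*
$$\partial_\tau X=-(f(\nu)\mathcal K)^\alpha\nu,$$
*where $\mathcal K$ is the Gauss curvature. After rescaling about the final point to fixed volume, the enclosed bodies converge in the Hausdorff metric to a dilate of the unique solution of (2).*

The main new ingredient is Proposition 5. The equation forces a weighted centroid of $\partial K$ to lie within a bounded multiple of the inradius from the origin. As a result, a fixed fraction of the cone-volume measure lies on the directions in which $K$ is thinnest. This gives Theorem 1(a) at once. For (b) we combine it with an approximate form of the Chou–Wang identity [CW].

## 2. Notation and standard facts

Standard facts about convex bodies are in [S]. We use the weak continuity of $S_K$, Minkowski's inequality with its equality case, and Minkowski's existence and uniqueness theorem, including continuous dependence on the measure.

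Let $o\in K$, and write
$$V=V(K),\qquad S=S_K(\mathbb S),\qquad r=r(K)=V/S,\qquad w(x)=h(x)+h(-x).$$
Thus $0\le h\le w$. By John's theorem, $z_J+E\subset K\subset z_J+nE$ for a point $z_J$ and a centred ellipsoid $E=AB^n$. Choose coordinates with $A=\operatorname{diag}(a_1,\dots,a_n)$ and $a_1\le\dots\le a_n$. The *eccentricity* of $K$ is $Q=a_n/a_1$. With constants depending only on $n$,
$$2|Ax|\le w(x)\le2n|Ax|,\quad V\asymp a_1\cdots a_n,\quad r\asymp a_1,\quad |X_i|\le2na_i\ \text{ for } X\in K. \tag{3}$$

Let $Dh=\nabla h+hx$ be the Euclidean gradient of $h$. If $S_K\ll dx$, then $X=Dh(\nu(X))$ for almost every $X\in\partial K$. The divergence theorem and Cauchy's projection formula then give
$$\int h\,dS_K=nV,\qquad \int x_n\,\partial_nh\,dS_K=V,\qquad \int|x_n|\,dS_K\le CV/a_n. \tag{4}$$

Put $m(t)=|\{x\in\mathbb S:|Ax|\le t\}|$. Then
$$m(t)\asymp\prod_{i=1}^n\min(1,t/a_i)\qquad\text{for }t\ge2a_1. \tag{5}$$
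Indeed, the segments from $o$ to this set lie in the box $|x_i|\le\min(1,t/a_i)$. Conversely, the set contains every $x\in\mathbb S$ with $|x_i|\le\min(1,t/a_i)/(2\sqrt n)$ for all $i\ge2$.

Finally, if $h\le R$ and $h$ is smallest at $x_0$, then $h(x)\le\min h+R|x-x_0|$. So for fixed $R$ and $k\ge n-1$,
$$\int h^{-k}dx\to\infty\quad\text{uniformly as }\min h\to0. \tag{6}$$

## 3. Two estimates for the Orlicz equation

In this section $o\in\operatorname{int}K$ and
$$dS_K=f\,g(h)\,dx,\qquad\lambda^{-1}\le f\le\lambda, \tag{7}$$
where $g$ is positive, continuous and nonincreasing on $(0,\infty)$.

**Proposition 5.** *The following hold with constants depending only on $n$ and $\lambda$, and not on $g$.*

*(i) There is a point $z$ with $|z|\le Cr$ and $z+c_1(K-K)\subset K$. In particular $h\ge c_1w-Cr$.*

*(ii) The set $\Omega=\{x\in\mathbb S: c_0r\le h(x)\le w(x)\le C_0r\}$ satisfies $\int_\Omega h\,dS_K\ge c_0V$.*

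*Proof.* (i) Let $M=2^{n+1}n$ and $U=\{h<Mr\}$. By (4),
$$S_K(\mathbb S\setminus U)\le nV/(Mr)=2^{-n-1}S. \tag{8}$$
Define
$$z=\frac{\int_Ug(h)\,Dh\,dx}{\int_Ug(h)\,dx},\qquad G(s)=\int_{\min(s,Mr)}^{Mr}g(t)\,dt.$$
The function $G(h)$ is Lipschitz on $\mathbb S$ and vanishes off $U$. Its gradient is $-\mathbf 1_Ug(h)\nabla h$ almost everywhere. Since $\int\nabla F\,dx=(n-1)\int Fx\,dx$ for Lipschitz $F$, we obtain
$$\int_Ug(h)\,Dh\,dx=\int_U\big(hg(h)-(n-1)G(h)\big)\,x\,dx.$$
On $U$, both $hg(h)$ and $G(h)$ lie in $[0,Mr\,g(h)]$, because $g$ is nonincreasing. Hence $|z|\le nMr$.

Fix $u\in\mathbb S$ and consider the cap
$$K'=\{X\in K:\ h(u)-\langle X,u\rangle\ge w(u)/2\}.$$
It contains a translate of $K/2$, so its surface area is at least $2^{1-n}S$. Its boundary consists of $\Gamma=K'\cap\partial K$ and a flat face, and the orthogonal projection of $\Gamma$ covers that face. So $\Gamma$ has area at least $2^{-n}S$. By (8), the part of $\Gamma$ with normals in $U$ has area at least $2^{-n-1}S$. Since $h(u)-\langle Dh,u\rangle\ge0$, equation (7) gives
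$$h(u)-\langle z,u\rangle\ge\frac1{\lambda^2S}\int_U\big(h(u)-\langle Dh,u\rangle\big)\,dS_K\ge c_1w(u),\qquad c_1=2^{-n-2}\lambda^{-2}.$$
As $w$ is the support function of $K-K$, this proves (i).

(ii) Choose the sign in $y=z\pm c_1a_1e_1$ so that $|y_1|\ge c_1a_1$. Then $|y|\le Cr$. Put
$$t_0=4n/c_1,\qquad\delta=c_1/(2t_0),\qquad E'=y+\delta E.$$
Since $2E\subset K-K$, part (i) gives $E'\subset K$.

Every $Y\in E'$ has $|Y_1|\ge c_1a_1/2$. By (3), the ray from $o$ through $Y$ therefore meets $\partial K$ at a point $tY$ with $t\le t_0$. If $\nu$ is an outer unit normal there, then
$$c_1w(\nu)-Cr\le h(\nu)=t\langle Y,\nu\rangle\le t_0\big(|y|+\delta w(\nu)\big).$$
By the choice of $\delta$, this gives $w(\nu)\le C_0r$.

For a Borel set $\omega\subset\mathbb S$, the number $\frac1n\int_\omega h\,dS_K$ is the volume of the union of the segments from $o$ to boundary points with a normal in $\omega$. Hence
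$$\int_{\{w\le C_0r\}}h\,dS_K\ge nV(E')\ge2c_0V$$
for some $c_0(n,\lambda)>0$. The set $\{h<c_0r\}$ contributes at most $c_0rS=c_0V$ to this integral. ∎

The second estimate involves the quantity
$$\theta(K)=\frac1V\int|x_n|\,h\,dS_K.$$

**Lemma 6.** *Suppose that $\phi(s):=\int_s^\infty g(t)\,dt\le\gamma sg(s)$ for all $s>0$. Let $\tilde f\in C^1(\mathbb S)$ be positive, with $|\tilde f/f-1|\le\varepsilon\le1$ and $|\nabla\log\tilde f|\le\Lambda$. Then*
$$\Big|\int\big(hg(h)-n\phi(h)\big)f\,dx\Big|\le C(n,\gamma)\,\big(\varepsilon+(1+\Lambda)\theta(K)\big)\,V.$$

*Proof.* The tangent field $\xi=x_n(e_n-x_nx)$ satisfies $|\xi|\le|x_n|$ and $\operatorname{div}\xi=1-nx_n^2$. Integrating $\operatorname{div}(\tilde f\phi(h)\xi)$ over $\mathbb S$ and using (7), we get
$$\int\frac{\tilde f}{f}\,(x_n\partial_nh-x_n^2h)\,dS_K=\int\phi(h)\big(\tilde f(1-nx_n^2)+\langle\nabla\tilde f,\xi\rangle\big)\,dx. \tag{9}$$
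By (3) and (4), $\int|x_n\partial_nh|\,dS_K\le CV$. So, by (4), the left side differs from $V$ by at most $C(\varepsilon+\theta)V$. Since $\phi(h)f\,dx\le\gamma h\,dS_K$, the right side differs from $\int\phi(h)f\,dx$ by at most $C\gamma(\varepsilon+(1+\Lambda)\theta)V$. Finally, $nV=\int hg(h)f\,dx$. ∎

## 4. Proof of Theorem 1

We apply Section 3 with $g(s)=s^{p-1}$. Constants depend on $n,p,\lambda$ unless stated otherwise. Put
$$\mu(t)=t^p\prod_i\min(1,t/a_i).$$

**Step 1: $p>-1$.** On $\Omega$ we have $h\asymp a_1$ and $|Ax|\le Ca_1$. Proposition 5(ii) and (5) give $V\le C\int_\Omega h^pdx\le C\mu(a_1)$.

Also $V\ge c\int h^pdx\ge ca_n^p$. For $p\le0$ this holds because $h\le2na_n$. For $p>0$ it holds because $K$ contains a point of norm at least $a_n$. So for every $p<1$,
$$c\,a_n^p\le V\le C\mu(a_1)\le C\,a_1^p/Q. \tag{10}$$
If $Q$ is bounded, then (10) and $V\asymp a_1^n$ give $a_1\asymp1$, and the bounds of the theorem follow. It therefore suffices to bound $Q$. For $p>-1$, (10) already gives $Q^{1+p}\le C$.

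**Step 2: $p\le-1$.** By (3) and (5),
$$V\ge c\int|Ax|^pdx=c|p|\int_0^\infty t^{p-1}m(t)\,dt\ge c\int_{a_1}^{a_n}\mu(t)\,\frac{dt}t.$$
The function $\log\mu$ is concave in $\log t$, so the minimum of $\mu$ on $[a_1,a_n]$ is at an endpoint. Since $\mu(a_n)=a_n^p$,
$$\min\{\mu(a_1),a_n^p\}\,\log Q\le CV\le C\mu(a_1).$$
If the minimum is $\mu(a_1)$, then $Q\le C$. This is always so for $p=-1$, because then $\mu(a_1)\le a_1^{-1}/Q=a_n^{-1}$. This proves (a). For $p<-1$ we may now assume that
$$a_n^p\le CV/\log Q. \tag{11}$$

**Step 3: $p<-1$, $p\ne-n$.** Let $0<\tau<1$ and suppose $Q\ge C/\tau$ with $C$ large. Proposition 5(i) gives $h\ge c\tau a_n$ on $\{|x_n|>\tau\}$. Splitting the integral that defines $\theta$ and using (11),
$$\theta(K)\le n\tau+C(\tau a_n)^p/V\le n\tau+C\tau^p/\log Q. \tag{12}$$

On the other hand, Lemma 6 applies with $\phi(s)=s^p/|p|$, and its left side equals $n|1+n/p|\,V$. Choose $\varepsilon_0(n,p)$ so that the term containing $\varepsilon$ is at most half of this. Then
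$$\theta(K)\ge c(n,p)/(1+\Lambda).$$
Taking $\tau$ small in terms of $n,p,\Lambda$ in (12) bounds $Q$. For continuous $f$, take for $\tilde f$ a mollification of $f$. This proves (b).

Finally, $\int h^{p-1}dx\le\lambda S\le C$, so (c) follows from (6). ∎

**Remark 7 (sharpness).** The following is a version of the construction in [JLW]. Let $p<-1$ and $B_\delta=\operatorname{diag}(1,\dots,1,\delta)$. Let $L_\delta$ be the symmetric body with $dS_{L_\delta}=|B_\delta y|^{-n-p}dy$. Since $n+p<n-1$, these densities converge in $L^1$ as $\delta\to0$. Hence $h_{L_\delta}\asymp1$ uniformly.

For $K=B_\delta^{-1}L_\delta$, the density of $h_K^{1-p}dS_K$ at $x=B_\delta y/|B_\delta y|$ is $\delta^{-2}h_{L_\delta}(y)^{1-p}$. So a dilate of $K$ solves (2) with $f\asymp1$, while its eccentricity is of order $1/\delta$.

## 5. Uniqueness

We first exclude solutions with the origin on the boundary. The proof is a quantitative variant of a reflection argument of Guan and Ni [GN].

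**Lemma 8.** *For $p<1$ there is $\varepsilon_1(n,p)>0$ such that, if $|f-1|\le\varepsilon_1$, every solution of (2) is positive.*

*Proof.* Suppose that $N=\{x\in\mathbb S:h(x)=0\}$ is nonempty. It is compact and lies in an open hemisphere, since $K$ has interior points. Let $u$ be the unit vector in the direction of the point of $\operatorname{conv}N$ nearest to $o$. Then $h(u)=0$, and $N$ lies in $H=\{x\in\mathbb S:\langle x,u\rangle>0\}$. Write $x^*=x-2\langle x,u\rangle u$.

Let $P$ be the projection of $K$ to $u^\perp$. For $y\in P$, let $\ell(y)$ be the length of the chord of $K$ over $y$, and let $X(y)$ be its upper endpoint. For almost every $y$ there is a unique outer normal $x(y)\in H$ at $X(y)$. The map $y\mapsto x(y)$ pushes Lebesgue measure on $P$ forward to $\langle x,u\rangle\,dS_K$ on $H$. So $v(y)=h(x(y))/\langle x(y),u\rangle$ satisfies
$$\int_Pv\le nV\le n\ell_0|P|,\qquad\ell_0=\max\ell. \tag{13}$$

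Since $X-\ell u\in K$ and $\langle X,u\rangle\le0$,
$$h(x^*)\ge\langle X-\ell u,x^*\rangle\ge h(x)+\ell\,\langle x,u\rangle.$$
On $-H$ we have $h>0$, and hence $dS_K=fh^{p-1}dx$ there. Computing $|P|$ from the lower boundary of $K$, and then using (2) on $H$, we find
$$\begin{aligned}|P|&=\int_Hf(x^*)h(x^*)^{p-1}\langle x,u\rangle\,dx\\
&\le\frac{1+\varepsilon_1}{1-\varepsilon_1}\int_H\Big(\frac{h(x)}{h(x^*)}\Big)^{1-p}\langle x,u\rangle\,dS_K
\le\frac{1+\varepsilon_1}{1-\varepsilon_1}\int_P\Big(\frac v{v+\ell}\Big)^{1-p}.\end{aligned}$$

By concavity, $\ell\ge\ell_0/2$ on a set of measure at least $2^{1-n}|P|$. By (13), $v>2^nn\ell_0$ on a set of measure at most $2^{-n}|P|$. Thus $v\le2^{n+1}n\ell$ on a set of measure at least $2^{-n}|P|$. The last integral is therefore at most $(1-c(n,p))|P|$, which is a contradiction for small $\varepsilon_1$. ∎

*Proof of Theorem 2.* Existence is known for $-n<p<1$ whenever $f$ lies between positive constants [CW, BBCY]. Positivity is Lemma 8. Suppose that uniqueness fails. Then there are $f_j\to1$ in $L^\infty$ and distinct support functions $h_j,k_j$ solving (2) with datum $f_j$.

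**Uniform convergence.** Apply Lemma 8 and Theorem 1, with $\tilde f=1$ in case (b). Every subsequence of the bodies has a further subsequence converging to a convex body, and the limit solves (2) with $f\equiv1$. The limit is positive by Lemma 8, and hence smooth with positive curvature by Caffarelli's regularity theory [C]. By [BCD] it is the unit ball. So $h_j,k_j\to1$ uniformly.

**Second derivatives.** We use the following theorem of Caffarelli [C]. For each $s<\infty$, a convex function with zero boundary values on a normalized convex domain satisfies a uniform interior $W^{2,s}$ estimate, provided its Monge–Ampère density is close enough to $1$ in $L^\infty$.

The restrictions of $h_j$ and $k_j$ to tangent planes of $\mathbb S$ converge locally uniformly to $\sqrt{1+|z|^2}$. The densities of the surface area measures tend to $1$ in $L^\infty$. Applying the theorem on small sections of fixed height, we see that for each $s<\infty$ the functions $h_j,k_j$ are eventually bounded in $W^{2,s}(\mathbb S)$.

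Let $b_j=\nabla^2h_j+h_jI$ and $b_j'=\nabla^2k_j+k_jI$. We have $\det b_j\to1$ in $L^\infty$ and $\int\operatorname{tr}b_j=(n-1)\int h_j$. Therefore
$$\int\big(\operatorname{tr}b_j-(n-1)-\log\det b_j\big)\,dx\to0.$$
The integrand is the sum of the nonnegative terms $t-1-\log t$ over the eigenvalues $t$ of $b_j$. So $b_j\to I$ in measure, and hence in every $L^s$. The same holds for $b_j'$.

**Linearization.** Put
$$U_j=\int_0^1\operatorname{cof}\big(tb_j+(1-t)b_j'\big)\,dt,\qquad T_j=\operatorname{tr}(b_j+b_j').$$
Then $U_j\to I$ in every $L^s$. For large $j$ the matrices $tb_j+(1-t)b_j'$ have determinant at least $1/2$, so $U_j\ge I/(2T_j)$. The tensor $U_j$ is weakly divergence free. This is the Codazzi identity for smooth functions, and it extends by approximation in $W^{2,s}$.

Fix $1<\sigma<2<\rho$ such that $W^{1,\sigma}(\mathbb S)$ embeds compactly in $L^\rho$. Let $v_j=(h_j-k_j)/\|h_j-k_j\|_\rho$. Subtracting the two equations gives, for Lipschitz $\chi$,
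$$\int U_j(\nabla v_j,\nabla\chi)\,dx=\int q_jv_j\chi\,dx, \tag{14}$$
where
$$q_j=\operatorname{tr}U_j+(1-p)f_j\int_0^1\big(th_j+(1-t)k_j\big)^{p-2}dt\ \to\ n-p\quad\text{in every }L^s.$$

Taking $\chi=v_j$ gives $\int|\nabla v_j|^2/T_j\le C$. Hölder's inequality then bounds $\nabla v_j$ in $L^\sigma$. So a subsequence of $v_j$ converges weakly in $W^{1,\sigma}$, and strongly in $L^\rho$, to some $v\ne0$. Passing to the limit in (14) gives $\Delta v+(n-p)v=0$. But $n-p$ lies strictly between the consecutive eigenvalues $n-1$ and $2n$ of $-\Delta$. This is a contradiction. ∎

## 6. Proof of Theorem 3

Put $g=1/\varphi$ and $\psi(s)=s^{n+1}g(s)$. Fix $\lambda$ with $\lambda^{-1}\le f\le\lambda$.

### 6.1. Constant $\psi$

This is the obstruction of [CW]. Any solution is positive by (6). Identity (9) holds in any orthonormal coordinates, and with $\tilde f=f$ it reduces to $\int h^{-n}\langle\nabla f,\xi\rangle\,dx=0$. This is impossible for $f=1+x_n^2$, where $\nabla f=2\xi$.

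### 6.2. Nonincreasing, nonconstant $\psi$

We use degree theory, starting from the following known result. There is $p\in(-n-1,-n)$ for which the unit ball is the only positive solution of (2) with $f\equiv1$. This is [LL2, Theorem 1.1] for $n\ge3$ (see also [R]), and [A2] for $n=2$. Fix such a $p$, and for $t\in[0,1]$ put
$$f_t=tf+1-t,\qquad g_t(s)=tg(s)+(1-t)s^{p-1},\qquad\phi_t(s)=\int_s^\infty g_t.$$
Let $c_0,C_0$ be as in Proposition 5. Replacing $\varphi(s)$ by $\varphi(as)$ only dilates the solutions. Taking $a$ small, we may assume that $\psi$ is not constant on $[C_0,\infty)$.

**Claim.** *All positive solutions of $dS_K=\kappa f_tg_t(h)\,dx$ with $t\in[0,1]$, $\kappa>0$ and $r(K)=1/n$ satisfy $1/C\le h\le C$, where $C$ is independent of $t$ and $\kappa$.*

Since $s^{n+1}g_t(s)$ is nonincreasing, we have $n\phi_t(s)\le sg_t(s)$. The inequality is strict for $s\le C_0$. By compactness there is $\delta>0$ such that
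$$sg_t(s)-n\phi_t(s)\ge\delta\,sg_t(s)\qquad\text{for }t\in[0,1],\ s\in[c_0/n,C_0/n].$$
Apply Section 3 to the function $\kappa g_t$. By Proposition 5(ii), the left side in Lemma 6 is at least $\delta c_0V$. Use that lemma with $t\tilde f+1-t$, where $\tilde f$ is a fixed, sufficiently close smooth approximation of $f$. We obtain $\theta(K)\ge c>0$.

Here $a_1\asymp1$. On $\{|Ax|\le2a_1\}$ we have $h\le C$, so (5) gives
$$V=S/n\ge c\kappa\,m(2a_1)\ge c\kappa\,a_n^{1-n}.$$
Let $0<\tau<1$ and suppose $a_n\ge C/\tau$ with $C$ large. On $\{|x_n|>\tau\}$, Proposition 5(i) gives $h\ge c\tau a_n\ge1$, and so $hg_t(h)\le C(\tau a_n)^{-n}$. Hence
$$\theta(K)\le n\tau+C\tau^{-n}/a_n.$$
For small $\tau$ this bounds $a_n$. Thus $h\le C$ and $V\asymp S\asymp1$.

Proposition 5(ii) now gives $c_0V\le C\kappa$, so $\kappa\ge c$. Since $g_t(s)\ge cs^{-n-1}$ for $s\le C$, we get $\int h^{-n-1}dx\le CS\le C$. The Claim follows from (6).

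**The fixed point map.** Let $\mathcal X$ be the Hölder space $C^{1/2}(\mathbb S)$, and let $\Pi$ be the $L^2$ projection onto linear functions. For positive $u\in\mathcal X$, let $\zeta\in\mathbb R^n$ be the unique minimizer of $\int e^{\langle\zeta,x\rangle}f_tg_t(u)\,dx$. The measure $e^{\langle\zeta,x\rangle}f_tg_t(u)\,dx$ has barycentre $o$. By Minkowski's theorem there is a unique body $L$ with $S_L$ proportional to this measure, $r(L)=1/n$ and $\Pi h_L=0$. Define
$$\mathcal T_t(u)=h_L+\Pi u+\langle\zeta,\cdot\rangle.$$
At a fixed point, applying $\Pi$ gives $\zeta=0$. So the positive fixed points are exactly the solutions in the Claim.

For large $R$, they all lie in the open set $\mathcal U=\{u:\|u\|_{\mathcal X}<R,\ \min u>1/R\}$. Uniform convergence of support functions implies convergence in $\mathcal X$. Hence $(t,u)\mapsto\mathcal T_t(u)$ is continuous from the uniform topology to $\mathcal X$, and so it is compact on $[0,1]\times\overline{\mathcal U}$. The Leray–Schauder degree of $\mathrm{Id}-\mathcal T_t$ on $\mathcal U$ is therefore independent of $t$.

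At $t=0$ the only fixed point is $u\equiv1$. The map $k\mapsto\det(\nabla^2k+kI)$ is a local diffeomorphism at $k=1$ from $C^{2,1/2}\cap\ker\Pi$ to $\mathcal X\cap\ker\Pi$, since its derivative is $\Delta+n-1$. So $\mathcal T_0$ is differentiable near $1$.

Suppose $v=\mathcal T_0'(1)v$. Applying $\Pi$ shows that the variation of $\zeta$ vanishes. Hence $\Delta v+(n-1)v=(p-1)v+\text{const}$. The normalization $r=1/n$ gives $\int v\,dx=0$, so the constant is zero. Since $2n<n-p<3(n+1)$, the number $n-p$ is not an eigenvalue of $-\Delta$. Thus $v=0$.

The degree is therefore $\pm1$, and $\mathcal T_1$ has a fixed point. It is a positive solution of (1).

### 6.3. Nondecreasing, nonconstant $\psi$

We use the min–max functional of [CW, BBC]. The new point is to choose the volume so that the infimum lies below the level at which bodies can degenerate.

Let $\psi_0=\psi(0+)$ and $\psi_\infty=\psi(\infty)$, so that $\psi_0<\psi_\infty\le\infty$. Let $\Phi$ be a primitive of $g$, chosen so that $\Phi(\infty)$ is $0$ or $\infty$. For $\varepsilon\ge0$ put $\Phi_\varepsilon(s)=\Phi(s)-\varepsilon s^{-n}/n$, and define
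$$J_\varepsilon(K)=\sup_{z\in\operatorname{int}K}\int f\,\Phi_\varepsilon(h_{K-z})\,dx,\qquad \mathcal I(K)=\min_{z\in K}\frac1n\int f\,h_{K-z}^{-n}\,dx.$$
Let $\beta=\sup_KV(K)\mathcal I(K)$. Taking $z=z_J$ shows that $0<\beta<\infty$.

**Claim.** *There are a body $K_0$ and a number $d_0$ such that, for all small $\varepsilon>0$, we have $J_\varepsilon(K)>J_0(K_0)$ whenever $V(K)=V(K_0)$ and $\operatorname{diam}K\ge d_0$.*

For $0<\eta<1$ let $\Theta(s)=\Phi(s)+(\psi_0+\eta)s^{-n}/n$. This function decreases near $0$ and tends to $\Phi(\infty)$ at infinity, so it is bounded below. Let $z$ attain $\mathcal I(K)$, and put $z'=(1-\eta)z+\eta z_J$. Then
$$h_{K-z'}\ge(1-\eta)h_{K-z}+\eta a_n|x_n|.$$
For $\varepsilon\le\eta$ it follows that
$$J_\varepsilon(K)\ge\int f\,\Theta(h_{K-z'})\,dx-\frac{(\psi_0+2\eta)\beta}{(1-\eta)^nV(K)}.$$
As $\operatorname{diam}K\to\infty$, the function $h_{K-z'}$ tends to infinity in measure. So the lower limit of the integral is at least $\Phi(\infty)\int f$.

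If $\Phi(\infty)=\infty$, any $K_0$ will do. If $\Phi(\infty)=0$, it suffices to find $K_0$ with $-V(K_0)J_0(K_0)>\psi_0\beta$, and then take $\eta$ small. Choose $K_1$ with $\psi_\infty V(K_1)\mathcal I(K_1)>\psi_0\beta$. The function
$$-t^n\Phi(ts)=\int_s^\infty\psi(t\sigma)\,\sigma^{-n-1}d\sigma$$
decreases in $s$, and increases to $\psi_\infty s^{-n}/n$ as $t\to\infty$. Apply Fatou's lemma along a convergent sequence of nearly optimal points of $K_1$. This gives
$$\liminf_{t\to\infty}\big(-V(tK_1)J_0(tK_1)\big)\ge\psi_\infty V(K_1)\mathcal I(K_1).$$
So $K_0=tK_1$ works for large $t$, and the Claim is proved.

The functional $J_\varepsilon$ is translation invariant and lower semicontinuous, and $J_\varepsilon\le J_0$. For small $\varepsilon>0$ it therefore has a minimizer $K_\varepsilon$ among bodies of volume $V(K_0)$, and $\operatorname{diam}K_\varepsilon\le d_0$. By (6), the supremum defining $J_\varepsilon(K_\varepsilon)$ is attained at an interior point, which we take as the origin. Then the measure $d\omega=f\,\Phi_\varepsilon'(h_{K_\varepsilon})\,dx$ has barycentre $o$, so $\omega=S_M$ for some convex body $M$.

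Since $\Phi_\varepsilon$ is concave, every body $L$ of volume $V(K_0)$ satisfies
$$0\le J_\varepsilon(L)-J_\varepsilon(K_\varepsilon)\le\int(h_L-h_{K_\varepsilon})\,dS_M.$$
Taking for $L$ a dilate of $M$ gives equality in Minkowski's inequality for $M$ and $K_\varepsilon$. These bodies are therefore homothetic, and
$$\varphi_\varepsilon(h_{K_\varepsilon})\,dS_{K_\varepsilon}=\kappa_\varepsilon f\,dx,\qquad\varphi_\varepsilon=1/\Phi_\varepsilon'.$$

As $\varepsilon\to0$, we have $\varphi_\varepsilon\to\varphi$ locally uniformly on $[0,\infty)$, because $\varphi(0)=0$. A subsequence of $K_\varepsilon$ converges to a body $K\ni o$ of volume $V(K_0)$. By weak continuity $K$ satisfies (1). The constant $\kappa$ is positive because $\int h\,dS_K>0$. ∎

## 7. Proof of Corollary 4

The flow contracts smoothly to a point [A1], which we take as the origin. Let $K_t$, $t\ge0$, be the bodies rescaled to fixed volume $V$, with $t$ the logarithm of the scale factor. Their support functions satisfy $\partial_th\le h$. Put
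$$d\sigma=\frac{h\,dS_{K_t}}{nV},\quad\rho=f\mathcal Kh^{p-1},\quad\bar\rho=\int\rho\,d\sigma,\quad\mathcal D(t)=\frac{\int\rho^{1+\alpha}d\sigma}{\bar\rho\int\rho^\alpha d\sigma}-1\ge0.$$
The entropy estimates of Böröczky and Guan [BG, Lemma 3.2] show that the diameters of $K_t$ are bounded, that $\bar\rho$ stays between positive constants, and that $\int_0^\infty\mathcal D\,dt<\infty$.

Suppose that $s_k\to\infty$ and $\mathcal D(s_k)\to0$. We argue as in [BG, §4]. Hölder's inequality gives $\|\rho/\bar\rho\|_{L^{1+\alpha}(\sigma)}\le1+\mathcal D$. By uniform convexity of $L^{1+\alpha}$, it follows that $\|\rho-\bar\rho\|_{L^{1+\alpha}(\sigma)}\to0$ along $s_k$. The total variation of $f\,dx-\bar\rho\,h^{1-p}dS_{K_{s_k}}$ is
$$nV\int|\rho-\bar\rho|\,h^{-p}d\sigma\le C\,\|\rho-\bar\rho\|_{L^{1+\alpha}(\sigma)}\Big(\int h^{1/\alpha^2}dS_{K_{s_k}}\Big)^{\alpha/(1+\alpha)}\to0.$$
So every limit of $K_{s_k}$ is a dilate of a solution of (2). By Theorem 2, $K_{s_k}\to K^*$, where $K^*$ is the dilate of volume $V$ of the unique solution.

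Now let $t_k\to\infty$ be arbitrary. Since $\mathcal D$ is integrable, there are $s_k\le t_k$ with $t_k-s_k\to0$ and $\mathcal D(s_k)\to0$. We have $K_{t_k}\subset e^{t_k-s_k}K_{s_k}$. So every limit of $K_{t_k}$ lies in $K^*$ and has the same volume, and therefore equals $K^*$. ∎
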